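\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lap}{\Delta}
\newcommand{\D}{\nabla}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Expanding Ricci solitons out of three-dimensional cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cone over any closed orientable Riemannian surface is the asymptotic cone of a complete expanding gradient Ricci soliton. No curvature, symmetry or smallness assumption is needed. The soliton can be found on any handlebody bounded by the surface. Thus every cone over a two-sphere is resolved by a soliton on $\RR^3$, and every cone over a surface of positive genus is resolved by infinitely many solitons. The proof uses a weighted flow that resembles Haslhofer's mass-decreasing flow.
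\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\gamma)$ be a closed, connected, orientable Riemannian surface, and consider the cone metric $g_C=dr^2+r^2\gamma$ on $(0,\infty)\times\Sigma$. An \emph{expander}, or expanding gradient Ricci soliton, is a complete Riemannian manifold $(M,g)$ with a function $F$ such that
\begin{equation}\label{soliton}
\Ric+\tfrac12 g=\D^2F.
\end{equation}
It is \emph{asymptotic to the cone} if the complement of a compact set can be identified with $(\rho,\infty)\times\Sigma$ in such a way that
\begin{equation}\label{asymp}
\abs{\partial^k(g-g_C)}=O(r^{-2-k})\qquad\textrm{for all }k\geq0,
\end{equation}
where $\partial$ is the covariant derivative of $g_C$. Such an expander generates a Ricci flow that is isometric to $tg$ at time $t>0$ and converges to the cone as $t\to0$. The basic existence problem asks which cones can be resolved in this way.\\

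Lott and Wilson \cite{LW} showed that there is no formal obstruction at infinity. Complete solutions, however, have been found only under additional assumptions. Symmetric examples come from ordinary differential equations, see e.g. \cite{Bry,FIK,BDGW,AK}. Cones with nonnegative curvature operator were treated by Schulze-Simon \cite{SS} and Deruelle \cite{Der}, see also \cite{CLP}, and there are perturbative constructions \cite{KoL,DL}. In higher dimensions one also has the theorem of Conlon-Deruelle for K\"ahler cones \cite{CD}, and the degree theory of Bamler-Chen for four-dimensional cones with nonnegative scalar curvature \cite{BC}. For a three-dimensional cone, even nonnegative scalar curvature means that $\gamma$ has Gauss curvature at least one. To our knowledge, the problem was open for general $\gamma$, already for $\Sigma=S^2$.\\

In this article we solve it for all $(\Sigma,\gamma)$. We prove that \emph{the interior of every handlebody with boundary $\Sigma$ carries an expander asymptotic to the cone over $(\Sigma,\gamma)$} (Theorem \ref{thmmain}). For $\Sigma=S^2$ this is an expander on $\RR^3$. In positive genus we obtain infinitely many expanders with the same asymptotic cone (Corollary \ref{cornonunique}).\\

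The mechanism resembles that of Haslhofer's mass-decreasing flow on asymptotically flat three-manifolds \cite{Has}. There, Ricci flow with surgery creates scalar curvature at the rate $2\abs{\Ric}^2$, and a conformal factor prescribed at infinity trades this scalar curvature for a loss of mass. Only a limited amount can be traded, since the mass stays nonnegative. The same paper uses a Perelman energy whose weight is fixed at infinity instead of having total integral one. We follow this last idea, with a weight that grows like $e^{r^2/4t}$. The flow then creates \emph{weighted} scalar curvature at a rate given by the square of the defect in (\ref{soliton}), and a continuous rescaling of the weight trades it for a loss of weighted volume. A truncation of this volume plays the role of the mass.\\

Several other ingredients have precedents. The weighted scalar curvature is due to Perelman \cite{P1}, and its normalization for expanders to Feldman-Ilmanen-Ni \cite{FIN}. Deruelle-Schulze \cite{DS} used Gaussian decay against the growing weight to define a relative entropy of two expanders with the same cone. Potentials that solve a forward heat equation were used for almost shrinking solitons by Bamler \cite{Bam} and Hallgren-Jian \cite{HJ}. For the trivial weight our monotonicity reduces to that of the normalized volume, used by Hamilton \cite{Ham} and Perelman \cite{P2} to find hyperbolic limits. Our use of least area disks is modeled on Hamilton's proof that cusps are incompressible.\\

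In Section \ref{secdef}, we define the flow. It consists of a singular Ricci flow in the sense of Kleiner-Lott and a solution of the heat equation. We show that its weighted scalar curvature is nonnegative, in spite of the singularities (Theorem \ref{thmflow}).\\

In Section \ref{secmass}, we prove that the mass decreases up to a flux term, which becomes arbitrarily small when the truncation is moved far out (Theorem \ref{thmmass}).\\

In Section \ref{seclong1}, we deduce that at most large times the rescaled flow is close to a complete expander with the prescribed conical end (Theorem \ref{thmlimit}).\\

In Section \ref{seclong2}, we choose these times so that the limit has no other ends and has the prescribed topology. This proves the main theorem.\\

Section \ref{secopen} lists some questions that remain open.

\section{Definition of the flow and long-time existence}\label{secdef}

A singular Ricci flow \cite{KL2} is a smooth spacetime $\cM$ with a time function $t$ and a time vector field $\partial_t$, whose time slices $\cM_t$ carry possibly incomplete metrics evolving by Ricci flow. The trajectory of $\partial_t$ through $x$ is its worldline $x(t)$. For $x\in\cM_t$, we write $P(x,b)$ for the track of the ball $B(x,b)$ during $[t-b^2,t]$. It is \emph{unscathed} if the ball is relatively compact and all its worldlines exist on this interval. A closed three-manifold is \emph{normalized} if the eigenvalues of its curvature operator lie in $[-1,1]$ and its unit balls have at least half the Euclidean volume. We rely on the following known results.

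\begin{theorem}[Perelman, Kleiner-Lott, Lai]\label{thmknown}
Every closed, oriented, normalized three-manifold is the initial slice of a singular Ricci flow $\cM$, which is a limit of Ricci flows with surgery and has the following properties.
\begin{enumerate}[(a)]
\item On each $\cM_{\leq T}$ the scalar curvature is proper and integrable, and the time slices have bounded volume. We have $R\geq-6$ and $tR\geq-\frac32$, and an upper bound for $tR$ gives a universal upper bound for $t\abs{\Rm}$.
\item For each $T$ there is a constant $C_*$ such that the following holds at all $x\in\cM_{\leq T}$ with $Q:=R(x)\geq C_*$. The set $P(x,C_*^{-1}Q^{-1/2})$ is unscathed with $\abs{\Rm}\leq C_*Q$, and at $x$ we have, with a universal constant $C_0$,
\begin{equation}\label{gradest}
\abs{\D R}\leq C_0R^{3/2},\qquad \abs{\partial_tR}\leq C_0R^2.
\end{equation}
Moreover, every path in the time slice from $x$ to a point with $R<Q/C_*$ passes through the center of a $10^{-3}$-neck on which $Q/C_*\leq R\leq C_*Q$.
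\item There is a universal $\eps_0>0$ with the following property. If $x\in\cM_0$, and if $B(x,b)$ has $\abs{\Rm}\leq b^{-2}$ and volume at least $(1-\eps_0)\frac{4\pi}{3}b^3$, then the worldline of $x$ exists until time $(\eps_0b)^2$, and $\abs{\Rm}\leq(\eps_0b)^{-2}$ along it.
\item For each $A<\infty$ there is a $K(A)<\infty$, independent of $\cM$, with the following property. Suppose that $x\in\cM_t$ with $2b^2<t$, that $P(x,b)$ is unscathed with $\abs{\Rm}\leq\frac14b^{-2}$, and that $B(x,b)$ has volume at least $A^{-1}b^3$. Then (\ref{gradest}) holds at all points of $B(x,Ab)$ with $R\geq K(A)b^{-2}$.
\end{enumerate}
\end{theorem}

Existence, (a) and (b) are contained in \cite[Sections 1 and 5]{KL2}. The last part of (a) is Hamilton-Ivey pinching, and (b) is part of the canonical neighborhood property. Statement (c) is Lai's pseudolocality theorem for singular flows \cite[Section 6]{Lai}, in the form with bounded initial curvature (compare \cite[10.3]{P1} and \cite[Theorem 3.1]{Chen}). Statement (d) is \cite[Proposition 6.3(b)]{P2}, see also \cite[Section 84]{KL1}. It is proved there for flows with surgery whose surgery parameter is small in terms of $A$ and $t$. It passes to $\cM$, since this parameter tends to zero along the approximating flows, which converge smoothly on compact subsets of $\cM$.\\

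Write $\Box=\partial_t-\Lap$, and fix a smooth nonincreasing function $\eta$ with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[1,\infty)$. Constants called $C_*$ may depend on the flow and on the time interval. The next lemma allows us to compute on $\cM$ as on a closed manifold.

\begin{lemma}\label{lemcalc}
Let $U$ be $\cM_{\leq T}$, or a closed part of it whose lateral boundary is a compact hypersurface made of worldlines.
\begin{enumerate}[(i)]
\item If a smooth function $v\leq C_*(1+\abs{R})$ satisfies $\Box v\leq0$ on $U$, and $v\leq0$ on the initial and lateral boundary, then $v\leq0$.
\item For $t_1\leq t\leq t_2$, let $\omega$ be a bounded smooth function on $U$ vanishing near the lateral boundary, let $Y$ be a smooth spatial vector field, and put $h=\partial_t\omega-R\omega+\dv(\omega Y)$. If $\abs{Y}^2+\abs{h}\leq C_*(1+\abs{R})$, then
\begin{equation*}
\int_{U_{t_2}}\omega\,dV-\int_{U_{t_1}}\omega\,dV=\int_{t_1}^{t_2}\int_{U_t}h\,dV\,dt.
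\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=R+7\geq1$. Then
\begin{equation*}
\Box Z^{1+\delta}=(1+\delta)Z^{\delta}\left(2\abs{\Ric}^2-\delta Z^{-1}\abs{\D R}^2\right).
\end{equation*}
By (\ref{gradest}) and $\abs{\Ric}^2\geq R^2/3$, for small $\delta>0$ this is nonnegative outside a compact set. Hence $\Psi=Z^{1+\delta}+C_*t$ satisfies $\Box\Psi>0$ for large $C_*$. For $\eps>0$ the set $\{v\geq\eps\Psi\}$ is compact, so the usual maximum principle gives $v\leq\eps\Psi$. This proves (i).

For (ii), differentiate the integral of the compactly supported function $\omega\chi_k$, where $\chi_k=\eta(R/k-1)$. By (\ref{gradest}), the extra term $\omega(\partial_t\chi_k+\langle Y,\D\chi_k\rangle)$ is bounded by $C_*R$, and it is supported in $\{R\geq k\}$. Since $R$ is integrable, we can let $k\to\infty$.
\end{proof}

From now on we fix $(\Sigma,\gamma)$ and a handlebody $N$ with $\partial N=\Sigma$. If $\Sigma$ is a sphere, then $N$ is a ball. In order to use Theorem \ref{thmknown}, we close up the cone at a large scale $L$.

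\begin{definition}[weighted mass-decreasing flow]\label{defflow}
Let $r_0$ be a large fixed constant and let $L\gg r_0$.
\begin{itemize}
\item Close the annulus $([r_0,4L]\times\Sigma,g_C)$ smoothly by attaching $N$ at $r=r_0$, with $r_0^2$ times a fixed metric, and a second copy of $N$ at $r=4L$, with $L^2$ times a fixed metric. For large $r_0$ the result is normalized. Let $\cM$ be the flow of Theorem \ref{thmknown} starting from it.
\item Choose a smooth function $\zeta$ with $0\leq\zeta'\leq1$, which is constant near $r_0$ and near $4L$ and satisfies $\zeta(r)=r$ on $[2r_0,3L]$. Let $\phi_0=\zeta(r)^2/4$, extended by constants to the two handlebodies.
\item Let $\phi$ be a solution of $\Box\phi=0$ on $\cM_{\leq L}$ with initial value $\phi_0$ and $0\leq\phi\leq4L^2$. For $t>0$ define the potential $F=\phi/t$ and the weight $u=t^{-3/2}e^F$.
\end{itemize}
\end{definition}

The \emph{soliton defect} and the \emph{weighted scalar curvature} of the flow are
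\begin{equation}
E=t\Ric+\tfrac12g-\D^2\phi,\qquad S=t\left(R-2\Lap F-\abs{\D F}^2\right)+F+\tfrac32.
\end{equation}
The functions $F$, $\abs{E}$ and $S$ are invariant under parabolic rescaling, and
\begin{equation}\label{hamid}
S-2\tr E=F-tR-t\abs{\D F}^2-\tfrac32.
\end{equation}

\begin{theorem}\label{thmflow}
For every large $L$ the flow exists on $[0,L]$. It satisfies $S\geq0$ and, with $\Lap_{\mathrm{Lich}}$ denoting the Lichnerowicz Laplacian,
\begin{gather}
(\partial_t-\Lap_{\mathrm{Lich}})E=0,\qquad \Box(tS)=2\abs{E}^2,\label{evol}\\
t(\partial_tu-Ru)+\dv(u\D\phi)=-Su,\label{evolu}\\
t\,\partial_tF+\langle\D\phi,\D F\rangle=\tr E-S.\label{evolF}
\end{gather}
\end{theorem}

\begin{proof}
We first construct $\phi$. Given $k$, the set $\{R\leq k\}\subset\cM_{\leq L}$ is compact. We can therefore divide $[0,L]$ into short intervals, on each of which this set lies in the interior of the track of a smooth compact domain. Solve the heat equation on these tracks one after another, with zero lateral values, each time starting from the previous solution extended by zero. The result lies between $0$ and $4L^2$ and is a smooth solution near $\{R\leq k\}$. By local parabolic estimates, a subsequence converges to the desired $\phi$ as $k\to\infty$. The same estimates, applied on the neighborhoods from Theorem \ref{thmknown}(b), give
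\begin{equation}\label{crude}
\abs{\D\phi}^2+\abs{\D^2\phi}\leq C_*(1+\abs{R}).
\end{equation}

Next, put $B=t\Ric+\frac12g$. The operator $\partial_t-\Lap_{\mathrm{Lich}}$ annihilates $\Ric$ and $\D^2\phi$, and maps $g$ to $-2\Ric$. Thus it annihilates $E=B-\D^2\phi$. Furthermore,
\begin{equation*}
tS=\left(t^2R+\tfrac32t\right)-2t\Lap\phi-\abs{\D\phi}^2+\phi,
\end{equation*}
and the standard evolution equations give
\begin{equation*}
\Box\left(t^2R+\tfrac32t\right)=2\abs{B}^2,\quad \Box(t\Lap\phi)=2\langle B,\D^2\phi\rangle,\quad \Box\abs{\D\phi}^2=-2\abs{\D^2\phi}^2.
\end{equation*}
This proves (\ref{evol}). Equations (\ref{evolu}) and (\ref{evolF}) follow by substituting $t\,\partial_tF=t\Lap F-F$.

Finally, $tS$ is smooth up to $t=0$, where it equals $\phi_0-\abs{\D\phi_0}^2\geq0$. By (\ref{evol}) and (\ref{crude}), Lemma \ref{lemcalc}(i) applies to $-tS$, and hence $S\geq0$.
\end{proof}

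\begin{rem}
Equation (\ref{evolu}) says that the measure $u\,dV$, transported along $\D F$, is rescaled at the rate $-S/t$. This resembles the conformal step of \cite{Has}, while the second equation in (\ref{evol}) resembles $\Box R=2\abs{\Ric}^2$.
\end{rem}

We now show that the conical region persists. Extend $r$ and $g_C$ to be constant along worldlines. In the rest of the article $L$ is large, and constants called $C$, $C_k$ or $\Lambda$ are \emph{independent of $L$}.

\begin{lemma}\label{lemext}
For some $\Lambda$, the worldlines starting in the initial annulus sweep out the whole region
\begin{equation*}
\cE=\{\Lambda\sqrt{t+1}\leq r\leq L,\ 0\leq t\leq L\}.
\end{equation*}
The hypersurface $\{r=L\}$ separates $\cM_{\leq L}$. If $\cN$ denotes its closed inner side, then $\phi\leq C(t+1)$ on the core $\cN\setminus\cE$. On $\cE$ we have
\begin{gather}
\abs{\partial^k(g-g_C)}\leq C_k\,t\,r^{-2-k},\qquad \abs{\D\phi-\tfrac r2\partial_r}\leq Ct^2r^{-3},\label{ext1}\\
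\abs{F-\tfrac{r^2}{4t}}\leq C,\qquad t\abs{\Rm}+\abs{E}+S\leq Ctr^{-2}.\label{ext2}
\end{gather}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thmknown}(c) with $b$ a small fixed multiple of $r$. For some $\Lambda_0\geq2r_0$, the flow then exists on $\{\Lambda_0\sqrt{t+1}\leq r\leq3L\}$ and satisfies $\abs{\Rm}\leq Cr^{-2}$ there. Shi's estimates with initial derivative bounds \cite[Theorem 3.29]{MT} show that on $\{2\Lambda_0\sqrt{t+1}\leq r\leq2L\}$ the metric is uniformly equivalent to $g_C$, with $\abs{\partial_t^l\partial^kg}\leq C_{k,l}r^{-k-2l}$.

The hypersurface $\{r=L\}$ separates the approximating flows with surgery, since it separates initially and surgery never joins two regions. A path connecting its two sides in $\cM_{\leq L}$ could be transferred to these flows, so there is no such path.

Let $\vartheta\geq0$ be a cutoff function that vanishes near $(-\infty,2\Lambda_0]$ and equals one on $[3\Lambda_0,\infty)$. Extend $r^2\vartheta(r/\sqrt{t+1})$ by zero to all of $\cN$. Its image under $\Box$ is bounded by $C$. For large $C$, the function
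\begin{equation*}
4r^2\vartheta\big(r/\sqrt{t+1}\big)+C(t+1)
\end{equation*}
is thus a supersolution which dominates $\phi$ at $t=0$ and at $r=L$. By Lemma \ref{lemcalc}(i) it dominates $\phi$ on $\cN$. This gives the bound on the core, with $\Lambda=4\Lambda_0$. Together with $\phi\leq4L^2$ it also gives $\phi\leq Cr^2$ on $\{2\Lambda_0\sqrt{t+1}\leq r\leq2L\}$. Local Schauder estimates up to the initial time yield $\abs{\partial_t^l\partial^k\phi}\leq C_{k,l}r^{2-k-2l}$ on $\cE$. By Taylor's theorem,
\begin{equation*}
g=g_C-2t\Ric_{g_C}+O(t^2r^{-4}),\qquad \phi=\tfrac14r^2+\tfrac32t+O(t^2r^{-2}),
\end{equation*}
with the corresponding estimates for all spatial derivatives. Since $\Ric_{g_C}(\partial_r,\cdot)=0$ and $\partial^2(r^2/4)=g_C/2$, this implies (\ref{ext1}) and (\ref{ext2}).
\end{proof}

\section{The mass}\label{secmass}

The weight grows like $e^F$, so the polynomial decay in (\ref{ext2}) does not control the flux of weighted volume through the conical region. We need Gaussian decay, including a polynomial factor.

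\begin{lemma}\label{lemgauss}
After increasing $\Lambda$, on $\cE\cap\{t\geq1\}$ we have
\begin{equation}\label{gauss}
\abs{E}+S\leq C\left(F^{-1}e^{-F}+t^{-1/2}\right).
\end{equation}
\end{lemma}

\begin{proof}
Increasing $\Lambda$ does not affect the constants in (\ref{ext2}), and it makes $F$ as large as we wish on $\cE$. Let $v=\abs{E}+S$. By (\ref{evol}), Kato's inequality and $S\geq0$, we have in the weak sense
\begin{equation*}
t\,\Box v\leq\left(Ct\abs{\Rm}+2\abs{E}\right)v\leq\tfrac14v.
\end{equation*}
On the other hand, $t\,\Box F=-F$, while (\ref{hamid}) and (\ref{ext2}) give $t\abs{\D F}^2=F-\frac32+O(F^{-1})$. For $\beta_1=F^{-1}e^{-F}$ and $\beta_2=t^{-1/2}F^{-1}$ we therefore obtain
\begin{align*}
\frac{t\,\Box\beta_1}{\beta_1}&=F+1-\left(1+\frac2F+\frac2{F^2}\right)t\abs{\D F}^2=\frac12+O(F^{-1}),\\
\frac{t\,\Box\beta_2}{\beta_2}&=-\frac12+1-\frac{2t\abs{\D F}^2}{F^2}=\frac12+O(F^{-1}).
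\end{align*}
Hence we can fix $\Lambda$ so that $\beta=\beta_1+\beta_2+tL^{-2}$ satisfies $t\,\Box\beta\geq\frac14\beta$.

By (\ref{ext2}) we have $v\leq C\beta_1$ at $r=\Lambda\sqrt{t+1}$, $v\leq C\beta_2$ at $t=1$, and $v\leq CtL^{-2}$ at $r=L$. The maximum principle for $t^{-1/4}(v-C\beta)$ on the compact region $\cE\cap\{t\geq1\}$ gives $v\leq C\beta$. Since $t\leq L$, this implies (\ref{gauss}).
\end{proof}

For $a>0$ and $1\leq t\leq L$, define the \emph{mass at level $a$} by
\begin{equation}
m_a(t):=\int_{\cN_t}\eta(F-a)\,u\,dV\geq0.
\end{equation}

\begin{theorem}\label{thmmass}
Let $a$ be large, and let $L$ be large in terms of $a$. Then $m_a(1)\leq Ca^{3/2}e^a$, and for $1\leq t_1\leq t_2\leq L$ we have
\begin{multline}\label{massineq}
m_a(t_2)+\int_{t_1}^{t_2}\int_{\cN_t}\eta(F-a)\,Su\,dV\,\frac{dt}{t}\\
\leq m_a(t_1)+Ca^{-1/2}\log\frac{t_2}{t_1}+Ca^{1/2}e^at_1^{-1/2}.
\end{multline}
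\end{theorem}

\begin{proof}
The function $\omega=\eta(F-a)u$ is bounded for $t\geq1$. It vanishes near $r=L$, because $F\geq L/4-C$ there. By (\ref{evolu}) and (\ref{evolF}),
\begin{equation*}
t\big(\partial_t\omega-R\omega+\dv(\omega\D F)\big)=-\eta(F-a)Su+\eta'(F-a)(\tr E-S)u,
\end{equation*}
and by (\ref{crude}) we may apply Lemma \ref{lemcalc}(ii). The last term is supported in the shell $\{a\leq F\leq a+1\}$. Since $F\leq C$ on the core, this shell lies in $\cE\cap\{\abs{r^2/4t-a}\leq C\}$, so its volume at time $t$ is at most $Ca^{1/2}t^{3/2}$. Lemma \ref{lemgauss} now gives
\begin{equation*}
\int_{\cN_t}\abs{\eta'(F-a)(\tr E-S)}\,u\,dV\leq Ca^{1/2}\left(a^{-1}+e^at^{-1/2}\right).
\end{equation*}
Integrating against $dt/t$ proves (\ref{massineq}).

For the initial bound, apply Lemma \ref{lemcalc}(ii) on $[0,1]$ with $Y=0$ and $\omega=\eta(r-2\Lambda)$, extended by one to the core. Since $R\geq-6$, Gronwall's inequality bounds the volume of the core at time one by $C$. The part of $\cE$ at time one where $F\leq a+1$ has volume at most $Ca^{3/2}$.
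\end{proof}

\begin{cor}\label{corgood}
There are numbers $a_L\to\infty$ and $\eps_L\to0$ as $L\to\infty$, and measurable sets $G_L\subset[\sqrt L,L]$, with the following properties. The set $[\sqrt L,L]\setminus G_L$ has measure at most $\eps_L\log L$ with respect to $dt/t$, and
\begin{equation}\label{good}
\int_{T/2}^{T}\int_{\cN_t\cap\{F\leq a_L\}}S\,t^{-5/2}\,dV\,dt\leq\eps_L\qquad\textrm{for all }T\in G_L.
\end{equation}
\end{cor}

\begin{proof}
Consider
\begin{equation*}
I_L(a)=\frac1{\log L}\int_1^L\int_{\cN_t\cap\{F\leq a\}}S\,t^{-5/2}\,dV\,dt.
\end{equation*}
Since $F\geq0$ and $m_a\geq0$, Theorem \ref{thmmass} gives $\limsup_{L\to\infty}I_L(a)\leq Ca^{-1/2}$ for large $a$. As $I_L$ is nondecreasing in $a$, it follows that $I_L(a)\to0$ for each fixed $a$. We can thus choose $a_L\to\infty$ and positive $\eps_L\to0$ with $I_L(a_L)\leq\eps_L^2$. Define $G_L$ by (\ref{good}). By Fubini's theorem, the integral of the left hand side of (\ref{good}) against $dT/T$ is at most $\eps_L^2\log L$. The claim follows from Chebyshev's inequality.
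\end{proof}

\section{Long-time behavior I}\label{seclong1}

We now take limits along the times in $G_L$. We have no a priori bound for $t\abs{\Rm}$ in the core. However, wherever a limit exists it is a soliton, and then (\ref{hamid}) bounds its curvature. This allows us to enlarge the region of convergence step by step.

\begin{theorem}\label{thmlimit}
Let $L_j\to\infty$ and $t_j\in G_{L_j}$, and let $x_j$ be a point of the $j$-th flow at time $t_j$ with $r=2\Lambda\sqrt{t_j}$. Then a subsequence of $(\cN_{t_j},t_j^{-1}g,F,x_j)$ converges smoothly, in the pointed sense, to a complete connected expander $(M,g,F)$ with
\begin{equation}\label{limitid}
F=R+\abs{\D F}^2+\tfrac32,\qquad R\geq-\tfrac32.
\end{equation}
It has an end $[2\Lambda,\infty)\times\Sigma$ on which (\ref{asymp}) holds, and $F$ is bounded on the complement of this end.
\end{theorem}

\begin{proof}
Rescale the flows, together with $\phi$ and $r$, so that $t_j$ becomes $1$. The boundary of $\cN$ then lies at $r\geq\sqrt{L_j}\to\infty$. By Lemma \ref{lemext}, there is a fixed $b>0$ such that the hypotheses of Theorem \ref{thmknown}(d) hold at $x_j(t)$ for all $t\in[\frac12,1]$ and all large $A$. The injectivity radius at $x_j$ is also bounded below.

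Fix a large $d_0$. By Theorem \ref{thmknown}(d) and Lemma \ref{lemext}, there is a constant $Q=Q(d_0)$ such that on the balls $B(x_j(t),4d_0)$, for $t\in[\frac12,1]$ and large $j$, we have $F\leq Q$, and (\ref{gradest}) holds wherever $R\geq Q$. For $d\leq d_0$ consider the statement
\begin{equation}\label{induct}
R\leq2Q\ \textrm{ on }B(x_j,d)\qquad\textrm{for all large }j.
\end{equation}
It holds for $d=b$ if $Q$ is large. Suppose that it holds for some $d$. Integrating the first inequality in (\ref{gradest}), we find $\delta=\delta(d_0)\in(0,1)$ such that $R\leq4Q$ on $B(x_j,d+2\delta)$. Since $R$ is proper, this ball is relatively compact.

Now follow the ball backwards in time. As long as $R\leq8Q$ on its track, the worldlines continue to exist and the curvature is bounded, by Theorem \ref{thmknown}(a). For a definite time, lengths therefore change by at most a factor of two, and the track stays in $B(x_j(t),4d_0)$. The second inequality in (\ref{gradest}) thus gives $\tau=\tau(d_0)\in(0,\frac12)$ such that the ball survives back to time $1-\tau$ with $R\leq8Q$.

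By Shi's estimates, the local version of Hamilton's compactness theorem \cite[Appendix E]{KL1}, and interior estimates for $\Box\phi=0$, every subsequence has a further subsequence along which $g$ and $\phi$ converge smoothly, locally on $B(x_j,d+2\delta)\times(1-\tau,1]$. Since $S\geq0$ and (\ref{good}) is scale invariant, $S$ vanishes on the limit. Then $E=0$ by (\ref{evol}). At time one this is (\ref{soliton}), and (\ref{limitid}) follows from (\ref{hamid}) and Theorem \ref{thmknown}(a). In particular, the limit satisfies $R\leq F\leq Q$ at time one. Hence (\ref{induct}) holds with $d+\delta$ in place of $d$.

After finitely many steps we reach $d_0$. Letting $d_0\to\infty$ and passing to a diagonal subsequence, we obtain a complete expander. The estimate for $g-g_C$ in (\ref{ext1}) is scale invariant, so the regions $\{r\geq2\Lambda\}$ subconverge to an end satisfying (\ref{asymp}). The bound for $F$ on the complement follows from Lemma \ref{lemext}.
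\end{proof}

\section{Long-time behavior II}\label{seclong2}

The expanders of Theorem \ref{thmlimit} might have further ends. Indeed, there are three-dimensional expanders with a cusp \cite{Ram}. We will show that this can be avoided by a suitable choice of the times $t_j$.

\begin{theorem}\label{thmmain}
Let $(\Sigma,\gamma)$ be a closed, connected, orientable Riemannian surface, and let $N$ be any handlebody with $\partial N=\Sigma$. Then $N\cup_\Sigma([1,\infty)\times\Sigma)$ carries a complete metric $g$ and a function $F$ that satisfy (\ref{soliton}) and (\ref{asymp}).
\end{theorem}

The proof has two parts: the limits contain no essential two-spheres, and the meridian disks of $N$ do not escape. Both use the following observation. If $R\geq-\frac32$, then for every tangent plane $P$,
\begin{equation}\label{plane}
\tr_P\Ric+1=\sec(P)+\tfrac12R+1\geq\sec(P)+\tfrac14.
\end{equation}

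We also need two theorems of Meeks-Yau on compact three-manifolds with strictly convex boundary. First, if $\pi_2\neq0$, then the least area among homotopically nontrivial maps of $S^2$ is attained by a minimal immersion \cite{MY1}. Second, a smooth simple closed curve in the boundary that is contractible in the manifold bounds a disk of least area, and this disk is a smoothly embedded minimal surface \cite{MY2}.

\begin{lemma}\label{lempi2}
Every limit $M$ in Theorem \ref{thmlimit} has $\pi_2(M)=0$.
\end{lemma}

\begin{proof}
For large $\rho$, the manifold $M$ deformation retracts to $W=M\setminus\{r>\rho\}$, which has strictly convex boundary. By (\ref{limitid}), $\abs{\D F}\leq C$ on $W$. Suppose that there is a smooth essential map $S^2\to W$, of area $A_0$.

Since $W$ may be noncompact, we first make a conformal change. Given $\eps>0$, by completeness there is a smooth function $\psi\leq1$ on $W$ with $\abs{\D\psi}\leq\eps$, equal to one near $\partial W$ and near the given sphere, such that $\{\psi\geq0\}$ is compact and $0$ is a regular value. For small $\delta>0$, the domain $\{\psi\geq\delta\}$ has strictly convex boundary in the metric $\psi^{-2}g$. So this metric admits an immersed minimal sphere $\Gamma$ of area at most $A_0$. With respect to $g$, this means that
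\begin{equation*}
\int_\Gamma\psi^{-2}\,dA\leq A_0,\qquad \abs{H}\leq2\eps\psi^{-1}.
\end{equation*}
By the Gauss equation, (\ref{plane}) and (\ref{soliton}), the Gauss curvature of $\Gamma$ in the metric induced by $g$ is at most $\dv_\Gamma\D F+H^2/4$. Therefore
\begin{equation*}
4\pi\leq\int_\Gamma\left(\abs{H}\abs{\D F}+\tfrac14H^2\right)dA\leq(2C\eps+\eps^2)A_0.
\end{equation*}
This is false for small $\eps$.
\end{proof}

Now let $c\subset\Sigma$ be a smooth simple closed curve that bounds a disk in $N$. For a large constant $\rho\geq2\Lambda$, for $L$ large in terms of $\rho$, and for $0\leq t\leq L$, put
\begin{equation*}
W_t=\cN_t\setminus\{r>\rho\sqrt{t+1}\},\qquad c_t=\{\rho\sqrt{t+1}\}\times c\subset\partial W_t.
\end{equation*}
The boundary $\partial W_t$ is strictly convex by (\ref{ext1}), and it moves with velocity $X=\frac{r}{2(t+1)}\partial_r$. Let $A(t)\in(0,\infty]$ be the infimum of the areas of smooth maps of the disk into $W_t$ with boundary $c_t$.

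\begin{lemma}\label{lemdisk}
The function $A$ is finite and Lipschitz on $[0,L]$. Each $A(t)$ is attained by an embedded minimal disk $D=D_t$, and for almost every $t$,
\begin{equation}\label{Aprime}
A'(t)\leq-\int_D\tr_D\Ric+\int_{\partial D}\langle X,n\rangle,
\end{equation}
where $n$ is the outward conormal.
\end{lemma}

\begin{proof}
Let $C_*$ be as in Theorem \ref{thmknown}(b), and fix $Q\geq C_*$ with $Q/C_*>\max_{\cE}R$. Suppose that $A(t)<\infty$, and take any competitor. Choose a regular value $Q'>C_*Q$ of $R$ on $W_t$, such that $R<Q'$ on the competitor. Change the metric in a thin collar of $\{R=Q'\}$ so that the compact manifold $W_t\cap\{R\leq Q'\}$ has strictly convex boundary. Let $D$ be a least area disk in it with boundary $c_t$.

We claim that $R<Q$ on $D$. Otherwise $D$ contains a point with $R=Q$. It then passes through the center of a $10^{-3}$-neck, which is disjoint from the collar and from $\partial W_t$. By Schoen-Yau \cite{SY}, if $R\geq R_0>0$ along a compact, connected, two-sided stable minimal surface with nonempty boundary, then all its points lie within distance $6R_0^{-1/2}$ of the boundary. The piece of $D$ in the neck violates this bound, which proves the claim.

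Every competitor can thus be replaced by one in $\{R<Q\}$ without increasing the area. Since $D$ minimizes among the latter, it attains $A(t)$. Cut off $X$ to a vector field supported near $\partial W_t$. The set $\{R\leq Q\}\cap\cM_{\leq L}$ is compact, so the flow of $\partial_t+X$ carries $D$ to competitors at all times $t'\in[0,L]$ within a uniform distance of $t$. It changes the area by a factor of at most $1+C_*\abs{t'-t}$. Since $A(0)<\infty$, it follows that $A$ is finite and Lipschitz. The first variation of area of these competitors gives (\ref{Aprime}).
\end{proof}

\begin{lemma}\label{lemmerid}
Let $c_1,\ldots,c_k\subset\Sigma$ be smooth simple closed curves that bound disks in $N$. Then the times $t_j$ in Theorem \ref{thmlimit} can be chosen so that all $c_i$, placed in a cross-section of the conical end, are contractible in $M$.
\end{lemma}

\begin{proof}
The rescaled area of $D_t$ stays bounded, but it drops at a definite rate whenever the disk reaches far from its boundary. We will see that the latter can therefore happen only for a small fraction of the time.

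Consider one curve $c=c_i$. For $t\leq1$, the inequality (\ref{Aprime}), the Gauss equation, the Gauss-Bonnet theorem and $R\geq-6$ give $A'\leq3A+C(\rho)$. Here the geodesic curvature of $\partial D$ is bounded by the curvature of $c_t$. Hence $A(1)\leq C(\rho)$.

For $t\geq1$ put $s=\log t$ and $\alpha(s)=A(t)/t$. In the rest of the proof, all geometric quantities refer to the metric $g/t$. Then (\ref{Aprime}) becomes
\begin{equation}\label{alphaprime}
\alpha'\leq-\int_D(\tr_D\Ric+1)+\int_{\partial D}\langle tX,n\rangle.
\end{equation}
By (\ref{plane}) and minimality, $\tr_D\Ric+1\geq K_D+\frac14$, where $K_D$ is the Gauss curvature of $D$. The Gauss-Bonnet theorem gives $\alpha'\leq C(\rho)-\alpha/4$. Consequently,
\begin{equation}\label{alphabound}
0\leq\alpha\leq C(\rho),\qquad \alpha'\leq C(\rho).
\end{equation}

To refine this, let $\sigma$ be the intrinsic distance from $\partial D$ in $D$. The inequality of Fiala and Hartman for parallel curves (\cite{Har}, see also \cite[Chapter 4]{SST}) states that for almost every $b\in(0,\max\sigma)$,
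\begin{equation*}
\abs{\{\sigma=b\}}\leq\abs{\partial D}+\int_0^b\Big(\int_{\{\sigma>b'\}}K_D-2\pi\chi(\{\sigma>b'\})\Big)db'.
\end{equation*}
The set $\{\sigma\leq b'\}$ is connected and contains $\partial D$. Hence the components of its complement are disks, and the Euler characteristic above is at least one. For $\ell>0$ put $\theta=\max(1-\sigma/\ell,0)$. Letting $b$ increase to $\min(\ell,\max\sigma)$, we obtain
\begin{equation}\label{fiala}
\int_D(1-\theta)K_D\geq2\pi\min\Big(1,\frac{\max\sigma}{\ell}\Big)-\frac{\abs{\partial D}}{\ell}.
\end{equation}
On the other hand, $\tr_D\Ric+1\geq\dv_D\D F-2\abs{E}$. Since $D$ is minimal, integration by parts yields
\begin{equation}\label{near}
\int_D\theta\,(\tr_D\Ric+1)\geq\int_{\partial D}\langle\D F,n\rangle-\alpha\sup_{\{\sigma\leq\ell\}}\left(2\abs{E}+\ell^{-1}\abs{\D F}\right).
\end{equation}
Moreover, (\ref{ext1}) gives $\abs{\partial D}\leq C\rho$, and $\abs{tX-\D F}\leq C\rho^{-3}+C\rho/t$ along $\partial D$, with $C$ independent of $\rho$.

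Now fix $\rho$ and $\ell$, and let $L\to\infty$. Theorem \ref{thmlimit} applies to every sequence of times in the sets $G_L$. Hence, uniformly for $t\in G_L$, on the $\ell$-neighborhood of $\partial W_t$ in $W_t$ we have $\abs{E}=o(1)$ and $\abs{\D F}^2\leq F+o(1)\leq C\rho^2$. Inserting (\ref{fiala}) and (\ref{near}) into (\ref{alphaprime}), we get for almost every $t\in G_L$
\begin{equation}\label{key}
\alpha'\leq C\rho^{-2}+\frac{C(\rho)}{\ell}+o(1)-2\pi\min\Big(1,\frac{\max\sigma}{\ell}\Big).
\end{equation}
Choose first $\rho$ and then $\ell$, so that for large $L$ the first three terms add up to at most $1/k$, for each of the $k$ curves.

Let $J=[\frac12\log L,\log L]$. Let $J_i$ be the set of $s\in J$ with $e^s\in G_L$ at which the function $\alpha$ belonging to $c_i$ satisfies $\alpha'\leq1/k-2\pi$. Integrating $\alpha'$ over $J$, and using (\ref{alphabound}), (\ref{key}) and Corollary \ref{corgood}, we find
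\begin{equation*}
2\pi\abs{J_i}\leq\abs{J}/k+C(\rho)(1+\eps_L\log L).
\end{equation*}
For large $L$, the sets $J_1,\ldots,J_k$ therefore cover less than half of $J$. We can thus choose $t\in G_L$ with $\log t\notin\bigcup_iJ_i$, such that (\ref{key}) holds for all $k$ curves. At this time, all $k$ disks have $\max\sigma<\ell$. They lie within a fixed distance of the base point, and the convergence in Theorem \ref{thmlimit} transfers them to $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $k$ be the genus of $\Sigma$, and let $c_1,\ldots,c_k$ be the boundaries of disjoint disks that cut $N$ into a ball. Let $M$ be a limit as in Lemma \ref{lemmerid}, or any limit from Theorem \ref{thmlimit} if $k=0$. Put $W=M\setminus\{r>\rho\}$ with $\rho$ large. This is a deformation retract of $M$, with boundary $\Sigma$. It remains to show that the identity of $\Sigma$ extends to a diffeomorphism from $N$ to $W$.

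By Dehn's lemma and the usual exchange of innermost disks, the curves $c_i$ bound disjoint embedded disks in $W$. A regular neighborhood of the union of $\partial W$ and these disks is a copy of $N$ with an open ball removed. Its inner boundary sphere is null-homotopic by Lemma \ref{lempi2}. In particular it is null-homologous, so the side not containing $\partial W$ is compact. Thus $W$ is compact. An embedded null-homotopic sphere bounds a compact contractible submanifold \cite[Proposition 3.10]{Hat}, and this submanifold is a ball by the Poincar\'e conjecture \cite{P1,P2,P3}. Filling in this ball gives the required diffeomorphism.
\end{proof}

\begin{cor}\label{cornonunique}
If $\Sigma$ has positive genus, then for every metric $\gamma$ there are infinitely many pairwise nonisometric expanders asymptotic to the cone over $(\Sigma,\gamma)$.
\end{cor}

\begin{proof}
For a handlebody $N$ with boundary $\Sigma$, let $V_N$ be the kernel of $H_1(\Sigma;\RR)\to H_1(N;\RR)$. It is a proper subspace. Every nonseparating simple closed curve bounds a disk in some $N$, so every primitive integral class lies in some $V_N$. Hence infinitely many subspaces occur.

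Suppose that $\Phi$ is an isometry between the expanders belonging to $N$ and $N'$. By (\ref{asymp}) we have $r\circ\Phi=r+O(1)$. After conjugation with larger and larger dilations, $\Phi$ subconverges to an isometry of the cone that preserves $r$, and hence comes from an isometry $\iota$ of $(\Sigma,\gamma)$. On a distant cross-section, $\Phi$ is homotopic to $\iota$ within the end. Thus $\iota_*V_N=V_{N'}$. The isometry group of $(\Sigma,\gamma)$ is compact, so it acts on homology through a finite group. Each isometry class of expanders therefore accounts for only finitely many subspaces.
\end{proof}

\section{Problems and Questions}\label{secopen}

Our argument proves existence, and leaves the following questions open.
\begin{itemize}
\item Is the expander of Theorem \ref{thmmain} determined by $\gamma$ and $N$?
\item Does Theorem \ref{thmlimit} hold for all times $t_j\in[\sqrt{L_j},L_j]$, rather than only for those in $G_{L_j}$?
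\item Can the handlebody be replaced by any compact three-manifold whose interior has a convex cocompact hyperbolic metric?
\item Which cones in higher dimensions are resolved by expanders, possibly with singularities?
\end{itemize}
Affirmative answers to the first and third question would give an analogue of Ahlfors-Bers theory, with a metric in place of a conformal structure at infinity. For the third question, Sections \ref{secdef}--\ref{seclong1} do not use that $N$ is a handlebody, so what is missing is a substitute for Lemma \ref{lemmerid}. For the fourth, the identities of Theorem \ref{thmflow} hold in dimension $n$ with $\frac n2$ in place of $\frac32$. The main obstacle there is the lack of a Ricci flow through singularities.

\begin{thebibliography}{99}

\bibitem{AK} S.~Angenent, D.~Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).

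\bibitem{Bam} R.~Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem{BC} R.~Bamler, E.~Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.

\bibitem{Bry} R.~Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, preprint (2005).

\bibitem{BDGW} M.~Buzano, A.~Dancer, M.~Gallaugher, M.~Wang, \emph{Non-K\"ahler expanding Ricci solitons, Einstein metrics, and exotic cone structures}, Pacific J. Math. 273 (2015).

\bibitem{CLP} P.-Y.~Chan, M.-C.~Lee, L.~Peachey, \emph{Expanding Ricci solitons coming out of weakly PIC1 metric cones}, preprint (2024).

\bibitem{Chen} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem{CD} R.~Conlon, A.~Deruelle, \emph{Expanding K\"ahler-Ricci solitons coming out of K\"ahler cones}, J. Differential Geom. 115 (2020).

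\bibitem{Der} A.~Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).

\bibitem{DL} A.~Deruelle, T.~Lamm, \emph{Weak stability of Ricci expanders with positive curvature operator}, Math. Z. 286 (2017).

\bibitem{DS} A.~Deruelle, F.~Schulze, \emph{A relative entropy and a unique continuation result for Ricci expanders}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{FIK} M.~Feldman, T.~Ilmanen, D.~Knopf, \emph{Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons}, J. Differential Geom. 65 (2003).

\bibitem{FIN} M.~Feldman, T.~Ilmanen, L.~Ni, \emph{Entropy and reduced distance for Ricci expanders}, J. Geom. Anal. 15 (2005).

\bibitem{HJ} M.~Hallgren, W.~Jian, \emph{Tangent flows of K\"ahler metric flows}, J. Reine Angew. Math. 805 (2023).

\bibitem{Ham} R.~Hamilton, \emph{Non-singular solutions of the Ricci flow on three-manifolds}, Comm. Anal. Geom. 7 (1999).

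\bibitem{Har} P.~Hartman, \emph{Geodesic parallel coordinates in the large}, Amer. J. Math. 86 (1964).

\bibitem{Has} R.~Haslhofer, \emph{A mass-decreasing flow in dimension three}, Math. Res. Lett. 19 (2012).

\bibitem{Hat} A.~Hatcher, \emph{Notes on basic 3-manifold topology}, lecture notes.

\bibitem{KL1} B.~Kleiner, J.~Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).

\bibitem{KL2} B.~Kleiner, J.~Lott, \emph{Singular Ricci flows I}, Acta Math. 219 (2017).

\bibitem{KoL} H.~Koch, T.~Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{Lai} Y.~Lai, \emph{Producing 3d Ricci flows with non-negative Ricci curvature via singular Ricci flows}, Geom. Topol. 25 (2021).

\bibitem{LW} J.~Lott, P.~Wilson, \emph{Note on asymptotically conical expanding Ricci solitons}, Proc. Amer. Math. Soc. 145 (2017).

\bibitem{MY1} W.~Meeks, S.-T.~Yau, \emph{Topology of three-dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980).

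\bibitem{MY2} W.~Meeks, S.-T.~Yau, \emph{The classical Plateau problem and the topology of three-dimensional manifolds}, Topology 21 (1982).

\bibitem{MT} J.~Morgan, G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs 3, 2007.

\bibitem{P1} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{P2} G.~Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.

\bibitem{P3} G.~Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem{Ram} D.~Ramos, \emph{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, preprint (2012).

\bibitem{SY} R.~Schoen, S.-T.~Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983).

\bibitem{SS} F.~Schulze, M.~Simon, \emph{Expanding solitons with non-negative curvature operator coming out of cones}, Math. Z. 275 (2013).

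\bibitem{SST} K.~Shiohama, T.~Shioya, M.~Tanaka, \emph{The geometry of total curvature on complete open surfaces}, Cambridge Tracts in Mathematics 159, 2003.

\end{thebibliography}

\end{document}
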